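# The Arakelov polytope and the Milnor–Wood inequality for varieties of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the degrees of the Hodge bundles of a polarized variation of Hodge structure, of any weight and over a base of any dimension, lie in an explicit polytope. On curves the polytope is optimal. In dimension $n$ the factor $1/2$ in the Arakelov inequality of Peters and Deligne becomes $1/(n+1)$, and equality for the Hodge filtration detects ball quotients. The same method gives the Milnor–Wood inequality for varieties of general type and Hermitian groups of any rank, together with uniformization in the case of equality.

## 1. Results

Let $X$ be a smooth complex projective variety of dimension $n$, $D$ a simple normal crossing divisor, and $H$ a nef $\mathbb Q$-divisor. Put $\deg\mathcal F=c_1(\mathcal F)\cdot H^{n-1}$, $\Omega=\Omega^1_X(\log D)$, and

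$$\kappa=\kappa(\Omega)=\max_{0\subseteq\mathcal A\subseteq\Omega}\ \frac{\deg\mathcal A}{\operatorname{rk}\mathcal A+1}.$$

If $\Omega$ is semistable of nonnegative degree, then $\kappa=\deg(K_X+D)/(n+1)$. This holds when $H=K_X+D$ is ample [Gu].

It also holds, by [Gu], in what we call the *canonical setting*. Here $X$ is of general type, $n\ge2$, $D=0$, the map $\pi:X\to X_{\rm can}$ to the canonical model is a morphism, and $H=\pi^*K_{X_{\rm can}}$. One can always make $\pi$ a morphism by blowing up. In this setting $\kappa=K_{X_{\rm can}}^n/(n+1)$.

Let $\mathbb V$ be a polarized complex variation of Hodge structure on $X\setminus D$ with unipotent local monodromy. (Remark 3.2 treats quasi-unipotent monodromy.) Let $F^\bullet$ be the Hodge filtration of its canonical extension and $(\bigoplus E^p,\theta)$ the associated Higgs bundle. Put $h^p=\operatorname{rk}E^p$. For $p>q$, let $r_{pq}$ be the rank of $\theta(\xi)^{p-q}:E^p\to E^q$, where $\xi$ is a general tangent vector at a general point.

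### Previously known results

**Curves.** The main theorem of Peters [Pe, Theorems 2.1 and 3.1], proved by an argument of Deligne, is

$$\deg E^p\le\tfrac12\deg\Omega\cdot\sum_{q<p}r_{pq}.\tag{1.1}$$

This is the bound his proof gives; the printed statement is slightly weaker. Related bounds are in [JZ], and [VZ1] treats subsheaves of the top Hodge bundle.

For general structure groups, Biquard, Collier, García-Prada and Toledo [BCGT] prove a sharp bound for one combination of degrees, the Toledo invariant. Linear conditions on the degrees of semistable chains on compact curves, without constraints on the $r_{pq}$, are given in [GHS, BGGH]. Bozec [Bo] treats nilpotent Higgs bundles of given Jordan type.

**Higher dimension.** In weight one, Viehweg and Zuo [VZ2] prove $\mu(E^1)-\mu(E^0)\le\mu(\Omega)$. Costantini, Greb and Tamborini [CGT] extend this to log canonical pairs. The factor $1/(n+1)$ and characterizations of ball quotients occur in weight one in [MVZ, Vi, CGT], with stability hypotheses on all symmetric powers of $\Omega$.

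In weight $w$, with $H=K_X+D$ ample, Shentu [Sh, §2] proves $\deg L\le\frac wnH^n$ for rank one subsheaves $L$ of the top Hodge bundle. His result also covers mixed variations.

**Milnor–Wood.** In the canonical setting, Koziarz and Maubon [KM1] prove Theorem C below for $\mathrm{SU}(p,q)$ with $q\le2$, $\mathrm{Spin}(p,2)$ and $\mathrm{Sp}(4,\mathbb R)$. Costantini and Greb [CG] extend this to klt varieties, again in rank at most two. In arbitrary rank the inequality was known for ball quotients [BI]. For holomorphic representations see [Sp].

### New results

A *diagram* $\Delta$ is a finite multiset of integer intervals $[a,b]$. Call it *admissible* if each $p$ lies in exactly $h^p$ of the intervals, and each pair $p>q$ lies in at most $r_{pq}$ of them. Define

$$y_p(\Delta)=\sum_{[a,b]\in\Delta,\ a\le p\le b}(2p-a-b),\qquad \Pi=\operatorname{conv}\{y(\Delta):\Delta\text{ admissible}\}.$$

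**Theorem A.** *The vector $(\deg E^p)_p$ lies in $\kappa\Pi$. In particular,*

$$\deg E^p\le\kappa\sum_{q<p}r_{pq},\qquad\deg F^p\le\kappa\sum_{a\ge p>b}r_{ab}.\tag{1.2}$$

*If $r_{p,p-k-1}=0$ for some $k\ge0$, then every subsheaf of $E^p$ has slope at most $k\kappa$.*

*On every curve with $\deg\Omega$ positive and even, each vertex of $\kappa\Pi$ is attained by a variation with Hodge numbers $h^p$ and ranks at most $r_{pq}$.*

On such a curve, Theorem A therefore determines all linear inequalities among the degrees that follow from the Hodge numbers and the bounds on the ranks. The inequality (1.1) is one of them. In higher dimension it improves the constant $w/n$ to $w/(n+1)$ for pure variations, and this constant is optimal.

**Theorem B.** *In the canonical setting, suppose that $\deg F^p=\kappa\sum_{a\ge p>b}r_{ab}>0$ for some $p$. Then $X_{\rm can}$ is smooth and is uniformized by the ball. This equality occurs in every dimension and every positive weight.*

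Now let $G_{\mathbb R}$ be a connected simple linear Lie group of noncompact Hermitian type and real rank $r$. A representation $\rho:\pi_1(X)\to G_{\mathbb R}$ has a Toledo invariant $\tau(\rho)$. We normalize it as in [KM1]; see §5.

**Theorem C.** *If $D=0$, then $|\tau(\rho)|\le r\kappa$ for every $\rho$. In the canonical setting this reads*

$$|\tau(\rho)|\le r\,\frac{K_{X_{\rm can}}^n}{n+1},$$

*and equality implies that $X_{\rm can}$ is smooth and is uniformized by the ball.*

There is no restriction on the rank, and the exceptional groups are included. In the case of equality, $\rho$ is thus a maximal representation of a uniform complex hyperbolic lattice. These are classified in [KM2, CM].

All these inequalities follow from Theorem 2.1, which bounds the slopes of all bundles associated with an arbitrary structure group.

Its proof uses Kempf's optimal cocharacter in the manner of Ramanan and Ramanathan [RR]. Semi-invariants were used to bound degrees in [BCGT], and the study of $\theta(\xi)$ for a single direction $\xi$ is central to [KM2]. Step 3 of the proof is a pointwise analogue of Simpson's deformation to a variation of Hodge structure [Si2]. The factor $1/(n+1)$ comes from Lemma 2.2.

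## 2. The inequality for an arbitrary group

Let $G\subset\mathrm{GL}(V)$ be a connected complex reductive group. Let $\mathfrak g=\bigoplus\mathfrak g_j$ be graded either by $\mathbb Z$, through a cocharacter, or by $\mathbb Z/2$, through an involution of $G$. Let $G_0$ be the connected reductive subgroup with Lie algebra $\mathfrak g_0$.

A *triple* $(N^+,Y,N)$ consists of elements, possibly all zero, satisfying

$$[Y,N]=-2N,\qquad[Y,N^+]=2N^+,\qquad[N^+,N]=Y.$$

By the graded Jacobson–Morozov theorem, every nilpotent $N\in\mathfrak g_{-1}$ belongs to a triple with $Y\in\mathfrak g_0$ and $N^+\in\mathfrak g_1$. Such *graded triples* form finitely many $G_0$-conjugacy classes.

Let $Z\subset\mathfrak g_{-1}$ be a closed $G_0$-stable cone. For a representation $W$ of $G_0$, let $w_Z(W)$ be the largest eigenvalue of $Y$ on $W$, maximized over all graded triples with $N\in Z$.

**Theorem 2.1.** *Let $C$ be a smooth projective curve, $\Omega$ any vector bundle of rank $n$ on $C$, and $P$ a principal $G_0$-bundle. Let $\theta\in H^0(P(\mathfrak g_{-1})\otimes\Omega)$. Assume that:*

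1. *at each point, the elements $\theta(\xi)$, for $\xi\in\Omega^\vee$, commute and lie in $Z$;*
2. *$\deg P(V)=0$, and every $\theta$-invariant subsheaf of $P(V)$ has degree at most $0$.*

*Then for every representation $W$ of $G_0$,*

$$\mu_{\max}(P(W))\le\kappa(\Omega)\,w_Z(W).$$

The constant $w_Z(W)$ is optimal for all $G$, $Z$ and $W$. To see this, take $\Omega=\omega_C$ in genus at least two, and push the uniformizing $\mathrm{SL}_2$-Higgs bundle forward along a triple. Then $P(W)=\bigoplus\omega_C^{j/2}$, where $j$ runs over the eigenvalues of $Y$ on $W$.

**Lemma 2.2.** *Let $\mathfrak a$ be a linear space of commuting nilpotent elements in the Lie algebra $\mathfrak l$ of a reductive group. Let $N\in\mathfrak a$ be general, and let $(N^+,Y,N)$ be a triple in $\mathfrak l$. Then every element of $\mathfrak a$ has $Y$-weights at most $-1$.*

*Proof.* There are finitely many nilpotent orbits, so the orbit of a general $N$ contains a neighbourhood of $N$ in $\mathfrak a$. Taking tangent spaces gives $\mathfrak a\subset[\mathfrak l,N]$. Also $\mathfrak a\subset\ker\operatorname{ad}N$. The intersection of the image and kernel of $\operatorname{ad}N$ is spanned by lowest weight vectors of nontrivial irreducible $\mathfrak{sl}_2$-modules. These have negative weight. ∎

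We use the following results of Kempf [Ke, Theorems 1.4, 3.4 and 4.2]. Let a reductive group act linearly over a field $k$ of characteristic zero. Let $S$ be an invariant subspace, and let $x\notin S$ be a $k$-point whose orbit closure meets $S$.

- There is a cocharacter $\nu$ over $\bar k$ with $\lim_{t\to0}\nu(t)x\in S$.
- Fix an invariant norm on cocharacters, defined over $k$. Among such $\nu$, the order of contact of $\nu(t)x$ with $S$, divided by $\|\nu\|$, has a maximum. It is attained by a cocharacter defined over $k$.

*Proof of Theorem 2.1.* A subbundle of $P(W)$ of rank $k$ has its determinant inside $P(W^{\otimes k})$, and $w_Z(W^{\otimes k})=k\,w_Z(W)$. It therefore suffices to bound the degree of a line subbundle $v:L\to P(W)$.

**Step 1: a semi-invariant.** By the theorems of Tsen and Steinberg, $P$ is trivial over $\mathbb C(C)$. Trivialize $P$, $\Omega$ and $L$ generically. Then $x=(\theta,v)$ is a $\mathbb C(C)$-point of $\mathfrak g_{-1}^n\oplus W$ outside $S=\{v=0\}$. We identify rational cocharacters with elements of $\mathfrak g_0$ and put $\|s\|^2=\operatorname{tr}_V(s^2)$.

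If the $G_0$-orbit closure of $x$ misses $S$, put $s=0$. Otherwise let $s$ be Kempf's cocharacter. Among cocharacters for which $\theta$ has nonnegative weights, it maximizes

$$(\text{lowest weight of }v)/\|s\|.$$

Maximal split tori are conjugate over $\mathbb C(C)$, so after changing the trivialization we may assume that $s$ is constant. Rescale $s$ by a positive rational number so that the lowest weight of $v$ is $\|s\|^2$.

In both cases we use the following notation.

- $M$ is the centralizer of $s$ in $G_0$, with Lie algebra $\mathfrak m$.
- $\mathfrak l$ is the centralizer of $s$ in $\mathfrak g$.
- $W_0\subset W$ is the eigenspace of $s$ with eigenvalue $\|s\|^2$.
- $x_0=(\theta_0,v_0)$ is the component of $x$ in $\mathfrak l_{-1}^n\oplus W_0$.
- $\psi$ is the rational character of $M$ with differential $\operatorname{tr}_V(s\,\cdot)$.

Fix $m_0>0$ with $m_0s$ integral. Let the reductive group

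$$\widetilde M=\{(g,t)\in M\times\mathbb G_m:\psi^{m_0}(g)\,t^{m_0}=1\}$$

act on $\mathfrak l_{-1}^n\oplus W_0$ by $(\theta,v)\mapsto(g\theta,tgv)$. Its invariants of bidegree $(d,m)$ in $(\theta,v)$ are the polynomials $f$ of that bidegree with $m_0\mid m$ and

$$f(g\theta,gv)=\psi^m(g)\,f(\theta,v)\qquad(g\in M).\tag{2.1}$$

We claim that some such $f$ with $m>0$ is nonzero at $x_0$. Suppose not. Invariants separate disjoint closed invariant sets, so the $\widetilde M$-orbit closure of $x_0$ meets $S$. If $s=0$, this contradicts the definition of $s$.

If $s\ne0$, we obtain a cocharacter $\nu$ of $M$ and a number $\delta>0$ such that $\theta_0$ has $\nu$-weights at least $0$, and $v_0$ has $\nu$-weights at least $\operatorname{tr}(s\nu)+\delta$. For small rational $\varepsilon>0$, the weights of $\theta$ under $s+\varepsilon\nu$ are nonnegative. Kempf's ratio for $s+\varepsilon\nu$ is at least

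$$\frac{\|s\|^2+\varepsilon\operatorname{tr}(s\nu)+\varepsilon\delta}{\|s+\varepsilon\nu\|}=\|s\|+\frac{\varepsilon\delta}{\|s\|}+O(\varepsilon^2).$$

This contradicts maximality and proves the claim. We may take $f$ with complex coefficients, since invariants commute with field extension.

**Step 2: semistability.** Let $Q\subset G_0$ be the parabolic subgroup of nonnegative $s$-weights. The generic trivialization gives a reduction $P_Q$, which extends over $C$ because $G_0/Q$ is proper. Let $P_M$ be the induced $M$-bundle.

Let $a_1>a_2>\cdots$ be the weights of $s$ on $V$. The subbundles $P_Q(V_{\ge a_i})$ are $\theta$-invariant. Hence

$$\deg P_M(\psi)=\sum_i(a_i-a_{i+1})\deg P_Q(V_{\ge a_i})\le0.$$

Moreover, $\theta_0$ is a global section of $P_M(\mathfrak l_{-1})\otimes\Omega$, and $v_0$ is a morphism $L\to P_M(W_0)$.

**Step 3: a nilpotent degeneration.** Fix a point $c\in C$ where the trivializations are regular and $f(x_0(c))\ne0$. This excludes only finitely many points.

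Let $\Sigma$ be the closure of the orbit of $x_0(c)$ under $M$ and the separate scalings of $\theta$ and $v$. Since $\theta_0=\lim_{t\to0}t^s\theta$, condition 1 holds at every point of $\Sigma$.

The ring $R=\mathbb C[\Sigma]^{\widetilde M}$ is a finitely generated bigraded domain. Among its nonzero bihomogeneous elements with $m>0$, there is therefore one, $f_1$, with minimal ratio $d/m$.

Let $\Sigma_0\subset\Sigma$ be the common zero set of the elements of $R$ of bidegree $(e,0)$ with $e>0$. Suppose that $f_1$ vanishes on $\Sigma_0$. The Nullstellensatz and the Reynolds operator then give $f_1^k=\sum g_ih_i$, with $g_i,h_i\in R$ bihomogeneous and $g_i$ of bidegree $(e_i,0)$, $e_i>0$. Some $h_i$ is nonzero and has a smaller ratio than $f_1$, a contradiction.

Thus there is a point $x'=(\theta',v')\in\Sigma_0$ with $f_1(x')\ne0$. The functions $\operatorname{tr}_V\theta(\xi)^k$, for $k\ge1$, vanish on $\Sigma_0$. So the elements $\theta'(\xi)$ are nilpotent. They also commute and lie in $Z$.

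**Step 4: the degree estimate.** Let $(d,m)$ be the bidegree of $f_1$. By reductivity, $f_1$ lifts to a polynomial of this bidegree satisfying (2.1). The group $\mathrm{GL}_n$ acts on the space of all such polynomials, and some irreducible summand does not vanish at $x'$.

This summand gives a $\mathrm{GL}_n$-equivariant polynomial map

$$\Phi:(\mathfrak l_{-1}\otimes\mathbb C^n)\oplus W_0\longrightarrow S_\lambda\mathbb C^n$$

of bidegree $(d,m)$, satisfying (2.1), with $\Phi(x')\ne0$. Here $S_\lambda$ is the Schur functor of a partition $\lambda_1\ge\dots\ge\lambda_n\ge0$ of $d$. Since $x'\in\Sigma$, we also have $\Phi(x_0(c))\ne0$. Hence $\Phi(\theta_0,v_0)$ is a nonzero morphism

$$L^m\longrightarrow S_\lambda\Omega\otimes P_M(\psi^m).$$

Let $\mu_1\ge\dots\ge\mu_n$ be the Harder–Narasimhan slopes of $\Omega$, with multiplicity. Tensor products of semistable bundles are semistable, so $\mu_{\max}(S_\lambda\Omega)\le\sum\lambda_i\mu_i$.

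The inequality $\mu_1+\dots+\mu_k\le\kappa(k+1)$ holds at the vertices of the Harder–Narasimhan polygon, and hence for all $k$. With $\lambda_{n+1}=0$, Step 2 now gives

$$m\deg L\le\sum_i\lambda_i\mu_i\le\kappa\sum_k(\lambda_k-\lambda_{k+1})(k+1)=\kappa(d+\lambda_1).\tag{2.2}$$

**Step 5: the weight estimate.** From now on let $f$ be the highest weight coordinate of $\Phi$. It has degree $\lambda_i$ in $\theta_i$. Replace $x'$ by a general $\mathrm{GL}_n$-translate. Then $f(x')\ne0$ by irreducibility, and $N=\theta'_1$ is general in the span of $\theta'_1,\dots,\theta'_n$.

Choose a graded triple $(N^+,Y,N)$ in $\mathfrak l$, and let $w$ be the largest eigenvalue of $Y$ on $W$. Since $s$ commutes with the triple, $\operatorname{tr}(sY)=\operatorname{tr}(s[N^+,N])=0$. So $f$ is invariant under $t^Y$, and

$$f(x')=t^{mw-d-\lambda_1}\,f\big(t^{Y+2}\theta'_1,\ t^{Y+1}\theta'_2,\dots,t^{Y+1}\theta'_n,\ t^{Y-w}v'\big).\tag{2.3}$$

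By Lemma 2.2, all arguments on the right converge as $t\to\infty$. Since $f(x')\ne0$, it follows that

$$d+\lambda_1\le mw.\tag{2.4}$$

Finally $w\le w_Z(W)$, so (2.2) and (2.4) prove the theorem. ∎

## 3. Proof of Theorem A

**Corollary 3.1.** *Let $P$ be a principal $G_0$-bundle on $X$, and let $\theta\in H^0(P(\mathfrak g_{-1})\otimes\Omega)$. Suppose that conditions 1 and 2 hold on every smooth curve in $X$ transverse to $D$. Then $\mu_{\max}(P(W))\le\kappa\,w_Z(W)$.*

*Proof.* Fix a subsheaf of $P(W)$. If $H$ is ample, restrict to a general complete intersection curve $C$ of large degree. The Harder–Narasimhan filtration of $\Omega$ restricts to that of $\Omega|_C$ [Fl]. Thus $\kappa$ and all degrees are multiplied by a common factor, and Theorem 2.1 applies.

If $H$ is nef, use $H+\varepsilon A$ with $A$ ample. Since $\Omega$ embeds in a sum of copies of a line bundle, the numbers $c_1(\mathcal A)\cdot H^iA^{n-1-i}$ are bounded above for $\mathcal A\subset\Omega$. Hence $\limsup_{\varepsilon\to0}\kappa_{H+\varepsilon A}\le\kappa_H$, and we pass to the limit. ∎

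*Proof of Theorem A.* Take $V=\bigoplus V^p$ with $\dim V^p=h^p$, and $G=\mathrm{GL}(V)$. Let $Z$ be defined by the conditions $\operatorname{rk}(N^{p-q}|_{V^p})\le r_{pq}$.

Condition 1 follows from $\theta\wedge\theta=0$ and semicontinuity of rank. On a curve, a $\theta$-invariant subsheaf is also invariant under the Higgs field of the restricted variation. That Higgs bundle is semistable of degree zero [Si1], so condition 2 holds.

For a graded triple with $N\in Z$, decompose $V$ into graded irreducible $\mathfrak{sl}_2$-modules. Their supports form an admissible diagram $\Delta$. On the degree $p$ part of a summand with support $[a,b]$, the element $Y$ acts by $2p-a-b$. Hence $\operatorname{tr}(Y|_{V^p})=y_p(\Delta)$.

Apply Corollary 3.1 to $W=\bigotimes(\det V^p)^{c_p}$. For all integers $c_p$ we get

$$\sum_pc_p\deg E^p\le\kappa\max_\Delta\sum_pc_p\,y_p(\Delta).$$

This says that $(\deg E^p)_p\in\kappa\Pi$.

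For $a\le p\le b$ we have

$$2p-a-b\le p-a,\qquad\sum_{j=p}^b(2j-a-b)=(b-p+1)(p-a).\tag{3.1}$$

The right-hand sides count the indices $q<p$ in $[a,b]$ and the pairs $i\ge p>j$ in $[a,b]$, respectively. This gives (1.2). Taking $W=V^p$ gives the assertion about subsheaves.

Finally, on a curve with $\deg\Omega$ positive and even, choose $L$ with $L^2=\Omega$. Then $\deg L=\kappa$. The stable Higgs bundle $L\oplus L^{-1}$, with its tautological Higgs field, comes from a variation with unipotent monodromy [Si1]. For each $[a,b]\in\Delta$, place its $(b-a)$-th symmetric power in Hodge degrees $a,\dots,b$. The direct sum has the required Hodge numbers and rank bounds, and its degree vector is $\kappa\,y(\Delta)$. ∎

**Remark 3.2 (quasi-unipotent monodromy).** The inequalities also hold for quasi-unipotent monodromy, with parabolic degrees. Pass to a finite cover of $C$ on which the monodromy is unipotent. The extended Higgs field takes values in the pullback of $\Omega|_C$, because a local root cover along $D$ pulls $\Omega$ back to the logarithmic cotangent bundle. Both $\kappa$ and the parabolic degrees are multiplied by the degree of the cover.

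**Example 3.3 (real variations).** A smaller structure group can give a smaller polytope. Consider a real variation of weight three with Hodge numbers $(1,h,h,1)$, where $h\ge2$, and take $G=\mathrm{Sp}(V)$. Only diagrams symmetric under $p\mapsto3-p$ occur.

Sort them by the interval containing $3$. For $y_3=0,1,2,3$, the coordinate $y_2$ lies in $[0,h]$, $[-1,h-2]$, $[2,h]$, $[1,h]$, respectively. So $(\deg E^3,\deg E^2)$ lies in $\kappa$ times the pentagon with vertices

$$(0,0),\quad(1,-1),\quad(3,1),\quad(3,h),\quad(0,h).$$

In particular $\deg E^2\le h\kappa$. For maximal ranks on a curve, (1.1) gives only $(h+1)\kappa$.

**Remark 3.4 (the Viehweg–Zuo inequality).** The proof also recovers the weight one inequality of [VZ2]. Let $\bar p=\sum ph^p/\sum h^p$, and let $\zeta$ act on $V^p$ by $p-\bar p$. Take for $W$ the character $j\operatorname{tr}(\zeta\,\cdot)$, with $j>0$ sufficiently divisible.

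Then $j\operatorname{tr}(\zeta s)=\|s\|^2\ge0$, so (2.1) applied to $\zeta$ gives $d\le mj\|\zeta\|^2$. If $\mu_{\max}(\Omega)\ge0$, the first inequality of (2.2) yields

$$\sum_pp\deg E^p\le\mu_{\max}(\Omega)\sum_ph^p(p-\bar p)^2.$$

In weight one this is $\mu(E^1)-\mu(E^0)\le\mu_{\max}(\Omega)$.

## 4. Equality and ball quotients

As in [VZ2, MVZ], we study the Higgs subsheaf generated by a line bundle.

**Proposition 4.1.** *In the canonical setting, let $\mathbb V$ be a polarized complex variation whose top Hodge bundle $L$ has rank one. Suppose that, for some $w\ge1$, we have $\theta(\xi)^{w+1}L=0$ for all $\xi$ and $\deg L=w\kappa$. Then $X_{\rm can}$ is a smooth ball quotient.*

*Proof.* **Descent.** By [Ta], $\pi_1(X)=\pi_1(X_{\rm can})$. The local system is therefore trivial near each fibre of $\pi$. By the theorem of the fixed part, the period map is constant on the fibres. Since $X_{\rm can}$ is normal, the period map descends, and the Hodge bundles come from vector bundles on $X_{\rm can}$. We work on the smooth locus of $X_{\rm can}$, with tangent bundle $T$.

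**The subsheaf generated by $L$.** Let $A_k$ be the image of $L\otimes\operatorname{Sym}^kT$ under the iterated Higgs field. Then $A=\bigoplus_{k=0}^wA_k$ is $\theta$-invariant. Put $a_k=\operatorname{rk}A_k$ and $b_k=\operatorname{rk}\operatorname{Sym}^kT$.

The ratios $a_k/b_k$ are nonincreasing. This is a classical property of Hilbert functions, and here is a proof. At the generic point, $A$ is a polynomial ring modulo a homogeneous ideal $I$. Passing to an initial ideal, we may assume that $I$ is monomial. Choose a uniformly random monomial $x^\alpha$ of degree $k$, and multiply it by $x_i$ with probability $(\alpha_i+1)/(k+n)$. The result is uniformly distributed in degree $k+1$, and a monomial in $I$ stays in $I$.

Put $\mu=\mu(\Omega)=\kappa(n+1)/n$. The sheaves $\operatorname{Sym}^kT$ are semistable, so

$$\deg A_k\ge a_k(w\kappa-k\mu).$$

The mean of $k\in\{0,\dots,w\}$ with weights $b_k$ is $wn/(n+1)$. Therefore

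$$0\ge\deg A\ge\mu\sum_ka_k\Big(\frac{wn}{n+1}-k\Big)=\frac{\mu}{\sum_k b_k}\sum_{j<k}(k-j)(a_jb_k-a_kb_j)\ge0.$$

Thus all ratios $a_k/b_k$ with $k\le w$ equal $a_0/b_0=1$. We conclude that

$$A\cong L\otimes\operatorname{Sym}^w(\mathcal O\oplus T),\qquad\deg A=0.$$

**Splitting.** Let $U$ be the open set where $A$ is a subbundle. The first Chern form of the Hodge metric on $A|_U$ is seminegative. If it vanishes, then $A|_U$ is a subvariation [Pe, Corollary 1.5].

On a general complete intersection curve, the saturation of $A$ is invariant and has nonnegative degree, hence degree zero. So the Chern form vanishes along such curves. Their tangent directions are dense, so it vanishes on $U$.

The resulting subvariation extends to $X_{\rm can}$, because $\pi_1(U)\to\pi_1(X_{\rm can})$ is surjective. Its total Hodge bundle $E'$ is locally free of degree zero. The inclusion $A\subset E'$ preserves rank and degree, and $K_{X_{\rm can}}$ is ample. So the inclusion is an isomorphism in codimension one.

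**Uniformization.** By reflexivity, $L\otimes T_{X_{\rm can}}$ is a graded piece of $E'$, and so is locally free. A klt variety with locally free tangent sheaf is smooth [GKKP, Theorem 6.1].

Now $E'\cong L\otimes\operatorname{Sym}^w(\mathcal O\oplus T)$ is flat as a smooth bundle. Let $x_0,\dots,x_n$ be the Chern roots of $\mathcal O\oplus T$, each increased by $c_1(L)/w$. From $\operatorname{ch}_1(E')=0$ we get $\sum x_i=0$. Then $\operatorname{ch}_2(E')$ is a positive multiple of $\sum x_i^2$, so this sum vanishes too.

These two equations give $2(n+1)c_2(T)=n\,c_1(T)^2$. Since $K_{X_{\rm can}}$ is ample, Yau's theorem [Ya] shows that $X_{\rm can}$ is a ball quotient. ∎

*Proof of Theorem B.* The top Hodge bundle of $\bigwedge^{\operatorname{rk}F^p}\mathbb V$ is $L=\det F^p$. Take a graded triple for a general $N=\theta(\xi)$. The line $L$ is killed by $N^+$. By (3.1), it has $Y$-weight $w=\sum_{a\ge p>b}r_{ab}$. Hence $N^{w+1}L=0$, and by continuity this holds for all $\xi$. Now apply Proposition 4.1.

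For the last assertion, take a compact quotient of the ball by a torsion-free lattice in $\mathrm{SU}(n,1)$. It carries a variation with Higgs bundle $L\oplus(L\otimes T)$, where $L^{n+1}=K_X$. The $w$-th symmetric power has $\deg F^w=w\kappa$ and $r_{wq}=1$ for $0\le q<w$. ∎

## 5. Proof of Theorem C

### Notation

We may assume that $G_{\mathbb R}$ is adjoint. Let $G$ be its complexification and take $V=\mathfrak g$. Write

$$\mathfrak g=\mathfrak p^-\oplus\mathfrak k\oplus\mathfrak p^+$$

for the eigenspaces, with eigenvalues $-1,0,1$, of a central element $z$ of $\mathfrak k$. We use the $\mathbb Z/2$-grading with $\mathfrak g_0=\mathfrak k$ and $\mathfrak g_{-1}=\mathfrak p=\mathfrak p^-\oplus\mathfrak p^+$.

Normalize the invariant form so that $(\alpha^\vee,\alpha^\vee)=2$ for long roots $\alpha$. Then $\chi=(z,\cdot)$ is the fundamental weight of the noncompact simple root. Fix $j>0$ such that $j\chi$ is a character of $G_0$. Let $a\mapsto a^*$ be the adjoint for a compatible compact form, and put $|a|^2=(a,a^*)$.

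We recall the structure theory of Harish-Chandra and Moore [Mo]. There are strongly orthogonal long roots $\alpha_1,\dots,\alpha_r$ and unit root vectors $e_i\in\mathfrak p^-$ with $[e_i^*,e_i]=\alpha_i^\vee$. Every element of $\mathfrak p^-$ is conjugate, under the maximal compact subgroup of $G_0$, to some $\sum c_ie_i$ with $c_i\ge0$. On the span of the $\alpha_i^\vee$, each root of $\mathfrak p^+$ restricts to $(\alpha_i+\alpha_k)/2$ or to $\alpha_i/2$.

This has two consequences.

**(a)** Let $(\beta^+,B,\beta)$ be a triple with $\beta\in\mathfrak p^-$ and $\beta^+\in\mathfrak p^+$. Then $\chi(B)\le r$. The eigenvalues of $B$ on $\mathfrak p^+$ lie in $\{0,1,2\}$, and they lie in $\{1,2\}$ if $\chi(B)=r$.

**(b)** For $b\in\mathfrak p^-$ we have $|[b^*,b]|^2\ge2|b|^4/r$. If equality holds and $|b|^2=r$, then $(b^*,[b^*,b],b)$ is a triple with $\chi([b^*,b])=r$.

The Toledo invariant is constant under deformation, so we may replace $\rho$ by its semisimplification. The equivariant harmonic map then gives a holomorphic $G_0$-bundle $P$ and a Higgs field $\theta\in H^0(P(\mathfrak p)\otimes\Omega)$ [Co, Si2]. Their restriction to any smooth curve is again harmonic. So conditions 1 and 2 hold with $Z=\mathfrak p$.

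In the normalization of [KM1], $\tau(\rho)=\pm\deg P(\chi)$. Replacing $z$ by $-z$ if necessary, we have $|\tau(\rho)|=\deg P(\chi)$.

### The inequality

Let $(N^+,Y,N)$ be a graded triple. Write $N=\beta+\gamma$ with $\beta\in\mathfrak p^-$ and $\gamma\in\mathfrak p^+$. The element $\beta$ is homogeneous for both $z$ and $Y$. The graded Jacobson–Morozov theorem therefore gives a triple $(\beta^+,B,\beta)$ with $\beta^+\in\mathfrak p^+$ and $[Y,\beta^+]=2\beta^+$. If the first triple commutes with a cocharacter $s$ of $G_0$, the second can be chosen to commute with $s$ as well.

**Lemma 5.1.** *We have $\chi(Y)\le r$. If equality holds, then $\chi(B)=r$ and all eigenvalues of $\operatorname{ad}(Y-B)$ are even.*

*Proof.* Let $U$ be a subspace of an $\mathfrak{sl}_2$-module that is stable under $Y$ and $N$. Then $N^k$ injects its weight $k$ part into its weight $-k$ part, so $\operatorname{tr}(Y|_U)\le0$. If equality holds, these injections are bijections, and the Lefschetz decomposition shows that $U$ is a submodule.

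Put $\sigma=z-B/2$. It commutes with $Y$ and $\beta$. By (a), $\gamma$ has nonnegative $\sigma$-weights. So each subspace $\mathfrak g_{\sigma\ge a}$ is stable under $Y$ and $N$. Summation by parts gives $\operatorname{tr}(\operatorname{ad}\sigma\operatorname{ad}Y)\le0$. Hence

$$\chi(Y)\le\tfrac12(B,Y)=(\beta^+,\beta)=\chi(B)\le r.$$

Suppose that equality holds. Then each $\mathfrak g_{\sigma\ge a}$ is stable under $N^+$. In particular $[N^+,\sigma]\in\mathfrak g_{\sigma\ge0}$, so $N^+$ has nonnegative $\sigma$-weights. Taking components of $\sigma$-weight zero gives

$$Y=[N_0^+,N_0],\qquad N_0=\beta+\gamma_0,\qquad[B,\gamma_0]=2\gamma_0.$$

Put $Y'=Y-B$ and $\varphi=[\beta,\gamma_0]$. Then $[Y',\varphi]=-4\varphi$ and $[\beta^+,\varphi]=2\gamma_0$.

Since $(\operatorname{ad}\beta)^3=0$, the centralizer $\mathfrak g^B$ splits as $\mathfrak c\oplus\mathfrak c'$. Here $\mathfrak c$ is the centralizer of $(\beta^+,B,\beta)$, and $\mathfrak c'$ is the zero weight space of the three-dimensional summands. The Weyl element of this $\mathfrak{sl}_2$ is an automorphism of $\mathfrak g$ acting by $+1$ on $\mathfrak c$ and by $-1$ on $\mathfrak c'$. In particular these two spaces are orthogonal. We have $Y'\in\mathfrak c$ and $\varphi\in\mathfrak c'$.

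Let $a\in\mathfrak g^B$ commute with $\varphi$. Applying the Weyl element shows that its component $a'\in\mathfrak c$ also commutes with $\varphi$. Then $a'$ commutes with $\gamma_0$, and hence with $N_0$. So $a'$ is orthogonal to both $Y=[N_0^+,N_0]$ and $B=[\beta^+,\beta]$. Therefore $(Y',a)=(Y',a')=0$.

The form is nondegenerate on $\mathfrak g^B$, so it follows that $Y'\in[\varphi,\mathfrak g^B]$. By Morozov's lemma, $Y'/2$ is the middle element of a triple containing $\varphi$. Its eigenvalues are therefore integers. ∎

Corollary 3.1 with $W=j\chi$ now gives $|\tau(\rho)|\le r\kappa$.

### The case of equality

Assume that we are in the canonical setting and that $|\tau(\rho)|=r\kappa$. We show that the $\mathfrak p^+$-component of $\theta$ vanishes, and then apply Proposition 4.1.

Call a tuple $(b_i)\in(\mathfrak p^-)^n$ *rigid* if the equations

$$[b_i,\gamma_k]=[b_k,\gamma_i]\qquad(1\le i,k\le n)\tag{5.1}$$

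have only the zero solution $(\gamma_i)\in(\mathfrak p^+)^n$. This condition is open and is invariant under $G_0\times\mathrm{GL}_n$.

Run the proof of Theorem 2.1 with $W=j\chi$ on a general complete intersection curve $C\subset X_{\rm can}$ of large degree. This curve lifts to $X$, and $\Omega|_C$ is semistable [Fl]. Let $c$ be as in Step 3. Let $\mathcal Z$ be the closure of the $(G_0\times\mathrm{GL}_n)$-orbit of $\theta(c)$. It contains $\theta'$. We shall find a rigid tuple in $\mathcal Z$.

Put $\ell=mj$. All inequalities in (2.2), (2.4) and Lemma 5.1 are now equalities, so

$$d=\frac{\ell rn}{n+1},\qquad d+\lambda_1=\ell r,\qquad\chi(Y)=r.\tag{5.2}$$

Since $W$ is a line, we can write the polynomial of Step 5 as $v^mf(\theta)$. Equation (2.1) becomes

$$f(e^a\theta)=e^{-\ell(u,a)}f(\theta)\qquad(a\in\mathfrak m),$$

where $u$ is $z$ minus a real multiple of $s$.

**Degeneration into $\mathfrak p^-$.** By (5.2), the exponent of $t$ in (2.3) is zero. Letting $t\to\infty$ gives $\theta''\in\mathcal Z$ with $f(\theta'')\ne0$. Its first entry is $N$, and its other entries have $Y$-weight exactly $-1$.

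Choose the triple $(\beta^+,B,\beta)$ of Lemma 5.1 in $\mathfrak l$, and put $Y'=Y-B$. By (a), the components of $\theta''$ have the following $Y'$-weights.

- The components in $\mathfrak p^+$ have negative weights.
- The component $\beta$ of $N$ has weight $0$.
- The other components in $\mathfrak p^-$ have weights in $\{0,1\}$, hence weight $0$ by Lemma 5.1.

Moreover $(u,Y')=0$, because $\chi(Y)=\chi(B)$ and $s$ is orthogonal to $[\mathfrak l,\mathfrak l]$. So $f$ is invariant under $t^{Y'}$. Thus $\lim_{t\to\infty}t^{Y'}\theta''$ is a point of $\mathcal Z\cap(\mathfrak p^-\cap\mathfrak l)^n$ at which $f$ is nonzero.

**A point of minimal norm.** We now use the minimization argument of Kempf and Ness, followed by Royden's averaging argument. Choose the compact form so that $s^*=s$. Let $b=(b_i)$ minimize $|b|^2=\sum|b_i|^2$ on the nonempty closed set

$$\mathcal Z\cap(\mathfrak p^-\cap\mathfrak l)^n\cap\{|f|=1\}.$$

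Put $J_{ik}=[b_i^*,b_k]$ and $J=\sum J_{ii}\in\mathfrak m$. The scale-invariant function $d\log|b|-\log|f(b)|$ has zero derivative at $b$ along every Hermitian $a\in\mathfrak m$. This gives $J=(\ell/d)|b|^2u$.

Rescale $b$ so that $|b|^2=nr$. Then $J=(n+1)u$ by (5.2). Since $[u,b_i]=-b_i$, we get

$$|J|^2=(n+1)(u,J)=(n+1)nr.$$

The $b_i$ commute, so the Jacobi identity gives $|J_{ik}|^2=(J_{ii},J_{kk})$. Put $b(\xi)=\sum\xi_ib_i$ and average over the unit sphere of $\mathbb C^n$:

$$\int\big|[b(\xi)^*,b(\xi)]\big|^2=\frac{|J|^2+\sum_{i,k}|J_{ik}|^2}{n(n+1)}=2r,\qquad\int|b(\xi)|^2=r.$$

By (b) and the Cauchy–Schwarz inequality, the first integral is at least $\frac2r\int|b(\xi)|^4\ge2r$. So equality holds throughout. For every unit vector $\xi$, the elements $b(\xi)^*$, $[b(\xi)^*,b(\xi)]$, $b(\xi)$ therefore form a triple as in (b).

Polarizing the identity $[[b(\xi)^*,b(\xi)],b(\xi)]=-2|\xi|^2b(\xi)$ gives

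$$[J_{ik},b_l]=-\delta_{ik}b_l-\delta_{il}b_k.$$

Together with its adjoint, this shows that the $J_{ik}$ satisfy the commutation relations of the matrix units of $\mathfrak{gl}_n$. By (a), each $J_{ii}$ has eigenvalues in $\{1,2\}$ on $\mathfrak p^+$.

**The tuple $b$ is rigid.** Let $(\gamma_i)$ solve (5.1). Apply $\operatorname{ad}b_1^*$ and $\operatorname{ad}b_2^*$ to the equation $[b_1,\gamma_2]=[b_2,\gamma_1]$. Regarding the $J_{ik}$ as operators on $\mathfrak p^+$, we obtain

$$J_{11}\gamma_2=J_{12}\gamma_1,\qquad J_{22}\gamma_1=J_{21}\gamma_2.$$

The operator $J_{12}$ raises the eigenvalue of $J_{11}$ by one, so its image lies in the eigenspace with eigenvalue $2$. Hence $2\gamma_2=J_{12}\gamma_1$. Similarly $2\gamma_1=J_{21}\gamma_2$, and so

$$J_{21}J_{12}\gamma_1=4\gamma_1.$$

But the triple $(J_{12},J_{11}-J_{22},J_{21})$ has weights in $\{-1,0,1\}$ on $\mathfrak p^+$. The eigenvalues of $J_{21}J_{12}$ therefore lie in $\{0,1\}$, and $\gamma_1=0$. Since $n\ge2$, the same argument applies to every index.

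**Conclusion.** The rigid tuple $b$ lies in the orbit closure of the $\mathfrak p^-$-component of $\theta(c)$. By openness, that component is rigid too. The equation $\theta\wedge\theta=0$ is exactly (5.1) for the two components of $\theta(c)$. So the $\mathfrak p^+$-component vanishes at $c$. As $C$ and $c$ vary, these points are dense in $X$, so it vanishes identically.

The harmonic map is thus holomorphic for one of the two invariant complex structures. The irreducible representation of $G$ with highest weight $j\chi$ then defines a polarized complex variation, graded by $z$. Its top Hodge bundle is the line bundle $L=P(j\chi)$, of degree $jr\kappa$.

For any triple as in (a), the highest weight line is killed by $\beta^+$ and has $B$-weight at most $jr$. Hence $\theta(\xi)^{jr+1}L=0$ for all $\xi$. Proposition 4.1 with $w=jr$ completes the proof of Theorem C. ∎
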